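\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\local}{$\mathsf{LOCAL}$\xspace}
\newcommand{\mpc}{$\mathsf{MPC}$\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Faster Matching and MIS in the Low-Memory \mpc Model,\\
and the Limits of Graph Exponentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{low-memory Massively Parallel Computation (\mpc)} model, each machine holds only $n^\delta$ words of an $n$-node graph. The fastest known algorithms for \emph{maximal matching} and \emph{maximal independent set (MIS)} in this model take $O(\sqrt{\log\lambda}\cdot\log\log\lambda+\log\log n)$ rounds on graphs of arboricity $\lambda$. On general graphs, the bound has stood at $O(\sqrt{\log n}\cdot\log\log n)$ since 2018.

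We solve both problems in $O(\sqrt{\log\lambda}+\log\log n)$ rounds with near-linear total memory, and hence in $O(\sqrt{\log n})$ rounds on all graphs. With $n^{1+\eps}$ additional total memory, the bound becomes $O(\log\lambda/\sqrt{\log n}+\log\log n)$.

We also give a lower bound for each of the two terms. First, if every node may keep $\poly(\Delta)$ pointers, where $\Delta$ is the maximum degree, then graph exponentiation needs $\Omega(\sqrt{\log\Delta/\log\log\Delta})$ rounds, however adaptively the pointers are chosen. Second, under the 1-vs-2-cycles conjecture, \emph{every} low-memory \mpc algorithm for either problem needs $\Omega(\log\log n)$ rounds. This was known for component-stable algorithms.
\end{abstract}

\section{Introduction}

The \emph{Massively Parallel Computation (\mpc)} model \cite{KSV10,GSZ11} describes clusters that process data too large for any one machine. For graph problems, its hardest regime is the one in which a machine cannot even list the nodes. The main tool there is \emph{graph exponentiation} \cite{LW10}: nodes repeatedly double the radius of the neighborhood they know, and then simulate many rounds of a distributed (\local) algorithm at once. For maximal matching and MIS, this leads to the following question.
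\begin{center}
\emph{How few rounds suffice with strongly sublinear memory,\\ and how far can graph exponentiation take us?}
\end{center}
Brandt, Fischer, and Uitto \cite{BFU18}, and independently Behnezhad, Derakhshan, Hajiaghayi, and Karp \cite{BDHK18}, reduced both problems in graphs of arboricity $\lambda$ to graphs of maximum degree $\poly(\lambda,\log n)$ in $O(\log^2\log n)$ rounds. Ghaffari, Grunau, and Jin \cite{GGJ20} sped up the reduction to $O(\log\log n)$ rounds, and Fischer, Giliberti, and Grunau \cite{FGG23} made it deterministic. Finishing with the algorithm of Ghaffari and Uitto \cite{GU19} gives
\[
O\big(\sqrt{\log\lambda}\cdot\log\log\lambda+\log\log n\big)
\]
rounds,\footnote{The running times in \cite{BFU18} quote the then concurrent algorithm of \cite{GU19} with a degree dependence of $O(\sqrt{\log\Delta})$. Its published dependence is $O(\sqrt{\log\Delta}\cdot\log\log\Delta)$; see \cite{BDHK18,GGJ20}.} which is still the state of the art \cite{BLMU26}. Whether $\poly(\log\log n)$ rounds suffice for all graphs is a central open problem \cite{GG25,ABGS25}.

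\paragraph{Low-Memory \mpc Model for Graph Problems}
The input is a graph $G$ with $n$ nodes, $m$ edges, and maximum degree $\Delta$, spread over machines with $O(n^\delta)$ words each, for an arbitrary constant $0<\delta<1$. In a round, every machine computes locally, and then sends and receives $O(n^\delta)$ words. Unless stated otherwise, the total memory is $\Ot(m+n)$, where $\Ot$ hides $\poly(\log n)$ factors. By w.h.p.\ we mean with probability at least $1-n^{-c}$, for any fixed $c\ge1$. Logarithms are binary, and $\Delta$ and $n$ are at least a large constant when they appear in running times.

\medskip
Our main result improves the dependence on the arboricity.

\begin{theorem}\label{thm:arb}
There is an $O(\sqrt{\log\lambda}+\log\log n)$-round low-memory \mpc algorithm that w.h.p.\ computes a maximal matching and an MIS in a graph with arboricity $\lambda$. With total memory $\Ot(m+n^{1+\eps})$, for any constant $\eps>0$, it takes $O(\log\lambda/\sqrt{\log n}+\log\log n)$ rounds.
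\end{theorem}

The first bound removes the factor $\log\log\lambda$ from \cite{GGJ20}, with the same memory. The second gives $O(\log\log n)$ rounds for all $\lambda\le 2^{O(\sqrt{\log n}\log\log n)}$. Both come from an algorithm for general graphs.

\begin{theorem}\label{thm:deg}
For every $1\le\Lambda\le n$, there is a low-memory \mpc algorithm with total memory $\Ot(m+n\Lambda)$ that w.h.p.\ computes a maximal matching and an MIS in
\[
O\left(\frac{\log\Delta}{\sqrt{\log(\Delta\Lambda)}}+\log\log\Delta+\log\log\log n\right)
\]
rounds. For $\Lambda=1$, this is $O(\sqrt{\log\Delta}+\log\log\log n)$.
\end{theorem}

To our knowledge, this is the first improvement on the $O(\sqrt{\log n}\cdot\log\log n)$ rounds of \cite{GU19,Ona18} for general graphs. A maximal matching also yields the usual approximations.

\begin{corollary}
A $2$-approximate maximum matching and a $2$-approximate minimum vertex cover can be computed w.h.p.\ within the bounds of Theorems~\ref{thm:arb} and~\ref{thm:deg}.
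\end{corollary}

One would like to get rid of the square root altogether. We show that exponentiation cannot do so. In a \emph{pointer algorithm with capacity $S\ge\Delta$}, every node has a state of unbounded size and at most $S$ \emph{contacts}. Initially, it knows $n$, its identifier, those of its neighbors, and a shared random string, and its contacts are its neighbors. In each round, it reads the entire states of its contacts, updates its own state, and chooses new contacts among all nodes it has heard of. This covers exponentiation with arbitrary sampling, pruning, and pipelining, as long as no node keeps more than $S$ pointers.

\begin{theorem}\label{thm:pointer}
There are constants $c_0,C>0$ such that the following holds for all large $\Delta$. Let $S\ge\Delta$, let
\[
1\le t\le \frac{c_0\log\Delta}{\sqrt{\log S\cdot\log\log\Delta}},
\]
and let $n\ge S^{Ct}$. Then no $t$-round pointer algorithm with capacity $S$ computes a maximal matching, or an MIS, with probability $0.9$ on all $n$-node graphs of maximum degree at most $\Delta$.
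\end{theorem}

For $S=\poly(\Delta)$, this gives $\Omega(\sqrt{\log\Delta/\log\log\Delta})$ rounds, and $\Omega((\log n/\log\log n)^{1/3})$ in terms of $n$. Our algorithm matches the former up to a factor $\sqrt{\log\log\Delta}$ (Remark~\ref{rem:pointer}).

Our last result concerns the additive term. The \emph{1-vs-2-cycles conjecture} states that, for every constant $\delta<1$, no algorithm with local memory $O(N^\delta)$ and polynomially many machines distinguishes an $N$-cycle from two $N/2$-cycles w.h.p.\ in $o(\log N)$ rounds.

\begin{theorem}\label{thm:cond}
Under the 1-vs-2-cycles conjecture, no low-memory \mpc algorithm with polynomial total memory w.h.p.\ computes a maximal matching in forests in $o(\log\log n)$ rounds. The same holds for MIS in graphs of maximum degree at most $2^{\log^\eps n}$, for any constant $\eps>0$.
\end{theorem}

Ghaffari, Kuhn, and Uitto \cite{GKU19} proved $\Omega(\log\log n)$ bounds for \emph{component-stable} algorithms, a restriction that is essential for some other problems \cite{CDP21}. Theorem~\ref{thm:cond} drops it. Thus, under the conjecture, maximal matching has complexity $\Theta(\log\log n)$ for $\log\lambda=O(\log^2\log n)$, and for $\log\lambda=O(\sqrt{\log n}\log\log n)$ with the larger total memory. Moreover, for matching, the degree reduction of \cite{BFU18} cannot be sped up beyond \cite{GGJ20}, since Theorem~\ref{thm:deg} finishes polylogarithmic degrees in $o(\log\log n)$ rounds.

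We do not settle the open problem for unrestricted \mpc algorithms. Theorem~\ref{thm:pointer} says nothing about algorithms that use global operations such as sorting in an essential way, or that give some nodes $n^{\Omega(1)}$ pointers. An unconditional superconstant lower bound for all algorithms would separate $\mathsf{NC}^1$ from $\mathsf{P}$ \cite{RVW18}.

\subsection*{Related Work}
Our algorithm doubles and halves marking probabilities as in \cite{SJX13,Gha16,Gha17}, and finishes by shattering \cite{BEPS16}. Restricting attention to the nodes that might be marked soon is the sparsification idea of \cite{GU19}, which \cite{Gha22} uses at several time scales. Pipelining appears in \cite{GGJ20}, where it overlaps the phases of the arboricity-based reduction. Saving memory by working only on high-degree nodes follows \cite{BDHK18}. What we add is a process that never has to stall nodes, and a schedule that makes the cost of exponentiation constant per simulated block of steps.

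Our hard instances are a variant of the cluster trees of Kuhn, Moscibroda, and Wattenhofer \cite{KMW16}. The closest result to Theorem~\ref{thm:pointer} is due to Azarmehr, Behnezhad, Ghafari, and Sudan \cite{ABGS25}. They use random cluster-tree graphs, and the rarity of distinguishing paths in them, to show that \emph{non-adaptive} local computation algorithms need $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries. We have to handle exponentially many rounds of adaptivity. Theorem~\ref{thm:cond} builds on the layered reduction of \cite{GKU19}. Random relabeling as a substitute for component stability was used for metric spanning trees in \cite{ABJ24}.

\section{Algorithm Outline and Roadmap}\label{sec:outline}

Both problems ask for an MIS in a \emph{conflict graph}, whose vertices we call \emph{items}. For MIS, this is $G$ itself. For matching, it is the line graph of $G$, which we never build in full. We write $N[v]$ for the closed neighborhood of an item $v$. In Sections~\ref{sec:outline} to~\ref{sec:mpc}, it is convenient to let $\Delta\ge2$ be \emph{twice} the maximum degree of the current graph, so that $|N[v]|\le\Delta$.

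For a set $U$ of nodes, let $H_U$ be the conflict graph induced by the items that touch $U$. These are the nodes of $U$ for MIS, and the edges with an endpoint in $U$ for matching. Our main lemma solves the problem on $H_U$, up to a harmless remainder.

\begin{lemma}\label{lem:stage}
Let $D$ be a power of two with $\sqrt{\delta\log\Delta}/12\le D\le\min\{\log\Delta,\sqrt{\delta\log n}/3\}$, or let $D=1$ if $\Delta$ is below a suitable constant $\Delta_0$. In $O(\log\Delta/D+\log D)$ rounds and with total memory $\Ot(m+n+2^{12D^2}|U|)$, one can w.h.p.\ compute an independent set $I$ of $H_U$ such that the set $B$ of items of $H_U$ outside $N[I]$ satisfies:
\begin{enumerate}
\item[(i)] $|B|\le10(m+n)\Delta^{-6}$;
\item[(ii)] every component of $H_U[B]$ has at most $\min\{\Delta^2\lceil\log n\rceil,n^{\delta/4}\}$ items.
\end{enumerate}
\end{lemma}

We first derive the algorithmic theorems from it.

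\begin{proof}[Proof of Theorem~\ref{thm:deg}]
A \emph{stage} applies Lemma~\ref{lem:stage}, adds $I$ to the solution, deletes $I$ and all items in conflict with it, and sets $B$ aside. Afterwards, no item of the current graph touches $U$.

If $\Lambda\ge\Delta$, we run one stage. We let $U$ contain all nodes, and let $D$ be the largest power of two not exceeding $\min\{\log\Delta,\sqrt{\delta\log\Lambda}/6\}$. Then $2^{12D^2}\le\Lambda$, and the stage takes $O(\log\Delta/\sqrt{\log\Lambda}+\log\log\Delta)$ rounds.

Otherwise, we let $U$ be the set of nodes of degree at least $\sqrt\Delta/2$, and $D$ the largest power of two not exceeding $\sqrt{\delta\log\Delta}/6$. Then $|U|\le4m/\sqrt\Delta$ and $2^{12D^2}\le\sqrt\Delta$, so the memory is $\Ot(m+n)$. The stage takes $O(\sqrt{\log\Delta})$ rounds and reduces $\Delta$ below $\sqrt\Delta$. We repeat until no edge is left; for MIS, the remaining nodes then join the solution. There are $O(\log\log\Delta)$ stages, and their round counts form a geometric series with sum $O(\sqrt{\log\Delta})$. In both cases, we use $D=1$ whenever $\Delta<\Delta_0$.

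It remains to handle the sets $B$. By \cite{GGR21}, a graph whose components have at most $s$ vertices, with $O(\log n)$-bit identifiers, admits a deterministic \local MIS algorithm with $r=\poly(\log s,\log^*n)$ rounds. For all stages in parallel, every item of $B$ collects its $r$-hop neighborhood in $H_U[B]$ by exponentiation, with $s$ as in (ii). This takes $O(\log r)=O(\log\log\Delta+\log\log\log n)$ rounds. It needs $O(s^3)\le O(n^\delta)$ words per item, and $\Ot(m+n)$ words in total by (i).

We then go through the sets $B$ one by one. We discard the items in conflict with the current solution, simulate the \local algorithm on the rest, and add its output to the solution. This costs $O(1)$ rounds per set. In the end, every item is in the solution or in conflict with it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arb}]
The degree reduction of \cite[Section~2]{GGJ20} takes $O(\log\log n)$ rounds and $\Ot(m+n)$ total memory. W.h.p., it finds a matching, or an independent set, whose remainder graph has maximum degree $\poly(\lambda,\log n)$. We apply Theorem~\ref{thm:deg} to that graph, with $\Lambda=1$ or $\Lambda=n^{\min\{\eps,1\}}$.
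\end{proof}

Lemma~\ref{lem:stage} is proved in two parts. Section~\ref{sec:central} describes a process with $O(\log\Delta)$ steps, grouped into blocks of $D$ steps. Section~\ref{sec:mpc} simulates one block every $O(1)$ rounds. The lower bounds are in Section~\ref{sec:lower}.

\section{A Centralized Algorithm}\label{sec:central}

\subsection{Algorithm Description}
Write $H=H_U$, and take all neighborhoods in $H$. Set
\[
a=10(c+10)/\delta,\qquad x=a\ln\Delta,\qquad K=12x+8,
\]
and let $T$ be the least multiple of $D$ that is at least $\log\Delta+14x+5$. The steps are $t=0,\dots,T-1$, and block $j\ge0$ consists of steps $jD,\dots,(j+1)D-1$.

At the start of step $t$, item $v$ has a \emph{weight} $p_t(v)$. It is \emph{active} if its weight is positive, and its \emph{load} is $d_t(v)=\sum_{u\in N[v]}p_t(u)$. Initially, all weights are $2^{-\lceil\log\Delta\rceil}$, so all loads are at most $1$. Every item has independent uniform numbers $r_t(v)\in[0,1)$, of which $O(\log\Delta)$ bits matter.

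\paragraph{Marking Phase}
Item $v$ is \emph{marked} in step $t$ if $r_t(v)<p_t(v)$. It is \emph{open} if none of its neighbors with a smaller identifier is marked.

\paragraph{Selection Phase}
Every open marked item joins $I$. These items and their neighbors get weight $0$ for good. Every other item halves its weight if it has a marked neighbor, and otherwise changes its weight from $p$ to $\min\{2p,1/2\}$.

\paragraph{Deferral Phase}
After the last step of each block, all active items whose load exceeds $K$ are \emph{deferred}: they simultaneously get weight $0$ for good.

\subsection{Proof of Correctness}
The set $I$ is independent, because two adjacent marked items cannot both be open, and the neighbors of $I$ are never marked again. By construction, every active item has load at most $K$ at the start of every block. We show that deferral is rare.

\begin{lemma}\label{lem:fail}
If the items of a set $A$ have pairwise distance at least $3$, then $\Pr[A\subseteq B]\le\Delta^{-a|A|}$.
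\end{lemma}

\begin{proof}
For an item $v$, let $P(v)=\sum_{t<T}d_t(v)$. Let $W(v)$ be the sum of $p_t(u)$ over all steps $t$ and all $u\in N[v]$ that are open in step $t$. Let $M(v)$ count the pairs $(t,u)$ such that $u\in N[v]$ is marked in step $t$. In a step, an open item at most doubles its weight, and any other item at least halves it. Summing over all steps gives $P(v)\le1+P(v)/2+3W(v)/2$, that is,
\begin{equation}\label{eq:load}
P(v)\le2+3W(v).
\end{equation}

Reveal the marks step by step, and within a step by increasing identifier. Just before the mark of $u$ in step $t$ is revealed, we know $p=p_t(u)$ and whether $u$ is open. If $u\in N[A]$, associate with $(t,u)$ the factor
\[
e^{5p/6}\cdot\mathbf 1[u\text{ is unmarked}]\quad\text{if $u$ is open},\qquad
e^{-p/6}\cdot(7/6)^{\mathbf 1[u\text{ is marked}]}\quad\text{otherwise}.
\]
Its conditional expectation is $(1-p)e^{5p/6}$ or $(1+p/6)e^{-p/6}$, and so is at most $1$. Hence the product $Z$ of all factors has $\E[Z]\le1$.

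Suppose that $A\subseteq B$. Then no item of $N[A]$ is ever both open and marked. The sets $N[v]$ for $v\in A$ are disjoint, so \eqref{eq:load} and $\ln(7/6)>1/7$ give
\[
Z=\prod_{v\in A}e^{W(v)-P(v)/6}(7/6)^{M(v)}\ge\prod_{v\in A}\exp\big(W(v)/2+M(v)/7-1/3\big).
\]
We claim that every exponent on the right is at least $x$. The lemma then follows from Markov's inequality.

If $v$ is deferred, then $K<2P(v)\le4+6W(v)$, so $W(v)/2-1/3>x$. Otherwise, $v$ is active in all $T$ steps. It halves its weight at most $M(v)$ times, and thus doubles it at most $\log\Delta+M(v)$ times. In each remaining step, $v$ is open and has weight $1/2$, which adds $1/2$ to $W(v)$. Hence $T\le\log\Delta+2M(v)+2W(v)$, and $W(v)/2+M(v)/7\ge(T-\log\Delta)/14>x+1/3$.
\end{proof}

\begin{lemma}\label{lem:shatter}
Property (i) of Lemma~\ref{lem:stage} holds with probability at least $0.9$, and property (ii) holds with probability at least $1-n^{-c-1}$.
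\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:fail} for single items and Markov's inequality. There are at most $n^2$ items, so if $\Delta\ge n^{\delta/10}$, then $B$ is empty except with probability $n^2\Delta^{-a}\le n^{-c-1}$.

Otherwise, let $u=\lceil\log n\rceil$, so that $\Delta^2u\le n^{\delta/4}$. In a component with more than $\Delta^2u$ items, we can greedily pick $u$ items such that each one after the first is at distance exactly $3$ in $H$ from the set of earlier ones. Counting spanning trees, $H$ has at most $n^2(4\Delta^3)^u$ sets of this form. By Lemma~\ref{lem:fail}, one of them lies in $B$ with probability at most $n^2(4\Delta^{3-a})^u\le n^{7-a}\le n^{-c-1}$.
\end{proof}

\section{Implementation of the Algorithm in \mpc}\label{sec:mpc}

Sorting and prefix sums take $O(1)$ rounds \cite{GSZ11}. As usual, they provide the following operations in $O(1)$ rounds, with memory near-linear in the input and output. We can look up the data of every item that occurs in a table. We can join two tables on a key, and compute the size of the join beforehand. Finally, every item can sum a value over its neighbors; in a line graph, this is done by summing at the two endpoints.

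If $\Delta<\Delta_0$, the process has $O(1)$ steps, which we execute directly. Otherwise, we have $K\le2^D$ for a suitable $\Delta_0$, because $K=O(\log\Delta)$ and $D=\Omega(\sqrt{\log\Delta})$.

To simulate a block, we need neighborhoods of radius $2D$ among the items that may be marked in it. Collecting them takes $L=\log(2D)$ doublings, and so we start $L$ blocks early. When the block is still $i$ blocks away, we know less about who will be marked, and the relevant degrees are $2^{O((i+1)D)}$. However, the radius is then only $2D/2^i$, so the neighborhoods have size $2^{O(D^2)}$ at all times.

\subsection{Candidates and Walks}
For a block $j$ and $0\le i\le L$, let $s=\max\{j-i,0\}\cdot D$, and define the set of \emph{candidates}
\[
C_{j,i}=\{v:\ r_t(v)<2^{t-s}p_s(v)\text{ for some step $t$ of block $j$}\}.
\]
Weights at most double in a step. Therefore $C_{j,L}\supseteq\dots\supseteq C_{j,0}$, and $C_{j,0}$ contains every item marked in block $j$. A \emph{walk} may move to a neighbor or stay put in each step. Let $\mathcal W_{j,i}$ be the table of all walks with $\rho_i=2^{L-i}$ steps in $H[C_{j,i}]$.

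\begin{lemma}\label{lem:walks}
We have $\E|\mathcal W_{j,i}|\le2^{12D^2}|U|$. W.h.p., at most $n^{\delta/2}$ walks of $\mathcal W_{j,0}$ start at any one item.
\end{lemma}

\begin{proof}
Write $C=C_{j,i}$, $\rho=\rho_i$, and $\mu=2^{(i+2)D}$. Condition on the weights at step $s$, which depend only on the numbers $r_t$ with $t<s$. Then the items lie in $C$ independently, each $v$ with probability at most $2^{(i+1)D}p_s(v)$. Active items have load at most $K\le2^D$, so each has at most $\mu$ candidates in its closed neighborhood in expectation.

The total weight is at most $K|U|$. This is clear for MIS. For matching, the active edges at a node of $U$ form a clique, whose weight is at most the load of any one of them. Hence $\E|C|\le\mu|U|$.

Let $g(v)=|N[v]\cap C|$. Charge each walk to a position at which $g$ is largest, and build the walk outwards from there. This shows that $|\mathcal W_{j,i}|\le(\rho+1)\sum_{v\in C}g(v)^\rho$. Next, $g(v)^\rho$ counts sequences of $\rho$ candidates in $N[v]$. Each entry either repeats $v$ or an earlier entry, for which there are at most $\rho$ choices, or is new, which contributes a factor of at most $\mu$ in expectation. So
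\[
\E[g(v)^\rho\mid v\in C]\le(\mu+\rho)^\rho\le(2\mu)^\rho.
\]
Since $\rho\log\mu=2D^2(i+2)/2^i\le4D^2$ and $\rho\le2D$, we obtain
\[
\E|\mathcal W_{j,i}|\le(\rho+1)\mu(2\mu)^\rho|U|\le2^{8D^2+4D}|U|\le2^{12D^2}|U|.
\]
For $i=0$, a Chernoff bound gives $g(v)\le6\cdot4^D+O(\log n)$ for all candidates w.h.p. Then at most $2^{4D^2}(\log n)^{O(D)}\le n^{4\delta/9+o(1)}$ walks start at any item.
\end{proof}

\subsection{Simulation of the Blocks}

\paragraph{Algorithm Details}
We run iterations $z=-L,\dots,T/D-1$. At the start of iteration $z$, the weights at the start of block $\max\{z,0\}$ are known. They determine $C_{z+i,i}$ for every $0\le i\le L$ such that $z+i$ is a block. For all these $i$ in parallel, we build $\mathcal W_{z+i,i}$ as follows.
\begin{itemize}
\item If $i=L$, we list the equal or adjacent pairs of candidates. For matching, this is a join on a common endpoint.
\item If $i<L$, we take $\mathcal W_{z+i,i+1}$ from the previous iteration and delete the walks that leave $C_{z+i,i}$. We then join the table with itself, concatenating walks in all possible ways.
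\end{itemize}
If $z\ge0$, we now simulate block $z$. Each candidate $v\in C_{z,0}$ gathers on one machine the walks of $\mathcal W_{z,0}$ that start at $v$, with the weights and random numbers of their items. Non-candidates are never marked in this block, so they do not influence anyone before the deferral phase. One marking and selection step depends on a $2$-hop neighborhood. Thus $v$ can compute in which steps of the block it is marked, and whether it joins $I$.

By summing over neighbors, every item of $H$ then learns whether a neighbor joined $I$, and in which of the $D$ steps it had a marked neighbor. This determines its new weight. One more summation gives the loads for the deferral phase.

\paragraph{Runtime}
Each iteration takes $O(1)$ rounds, and there are $T/D+L=O(\log\Delta/D+\log D)$ iterations.

\paragraph{Memory Footprint}
There are $\poly(\log n)$ tables, and each row has $\poly(\log n)$ words. By Lemma~\ref{lem:walks} and Markov's inequality, with probability at least $0.9$ all tables fit into $\Ot(2^{12D^2}|U|)$ words. W.h.p., the data gathered by each candidate fits on one machine. Everything else takes $\Ot(m+n)$ words.

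We execute $O(\log n)$ independent runs in parallel, and abort any run that is about to exceed these bounds. By Lemma~\ref{lem:shatter}, w.h.p.\ some run finishes and satisfies (i), and all runs satisfy (ii). We output such a run. This proves Lemma~\ref{lem:stage}.

\begin{remark}\label{rem:pointer}
Suppose that $n\le2^{\log^2\Delta}$ and $S\ge\Delta^4$. Run a single stage on all nodes, with $D$ a small constant times $\min\{\log\Delta,\sqrt{\log S}\}$. Then $4^D\gg\log n$, so w.h.p.\ all degrees in $H[C_{j,i}]$ are $O(2^{(i+2)D})$, and only $2^{O(D^2)}$ walks start at each item. No parallel runs are needed, and each node can maintain the walks and the final components of its own items with $S$ contacts. This is a pointer algorithm with $O(\log\Delta/\sqrt{\log S}+\log\log\Delta)$ rounds.
\end{remark}

\section{Lower Bounds}\label{sec:lower}

Both lower bounds use one system of node types, which we describe first. From now on, $\Delta$ is again an upper bound on the degree.

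\subsection{Node Types}
Let $k$ be large and $\beta=100k$. A \emph{label} is a random $\ell\in\{0,\dots,k\}$ with $\Pr[\ell\ge i]=\beta^{-i}$, and we write $q_i=\Pr[\ell=i]$. The \emph{types} are $1,\dots,k,\infty$, and an extra value $0$ means ``no node''. Define weights by $\mu(\infty)=1$ and, for $\sigma=k,\dots,1$,
\[
\mu(\sigma)=\beta^{\sigma-1}q_\sigma\sum_{\tau\ge\sigma+2}\mu(\tau),
\]
where the sum includes $\tau=\infty$. The factor $\beta^{\sigma-1}q_\sigma$ is $(\beta-1)/\beta^2$ for $\sigma<k$, and $1/\beta$ for $\sigma=k$. Hence each $\beta^{2k}\mu(\sigma)$ is an integer, $\mu(\sigma)\ge1/(2\beta)$, and
\begin{equation}\label{eq:small}
\mu(1)+\dots+\mu(k)\le(1+1/\beta)^k-1\le1/50.
\end{equation}

\paragraph{Child Rule}
A child of a node of type $\sigma$ draws a label $\ell$. If $\ell\le\sigma-2$, its type is $\ell$. Otherwise it is \emph{lifted}: its type is drawn from the types $\tau\ge\sigma+2$, with probability proportional to $\mu(\tau)$.

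\medskip
Let $P(\sigma,\tau)$ be the probability that the child has type $\tau$. Then $P(\sigma,\tau)=q_\tau$ for finite $\tau\le\sigma-2$. Equal or consecutive types are never adjacent; in particular, $P(\infty,\infty)=0$. A child of a finite type $\sigma$ is lifted with probability $\beta^{1-\sigma}$, so the definition of $\mu$ gives
\begin{equation}\label{eq:rev}
\mu(\sigma)P(\sigma,\tau)=\mu(\tau)P(\tau,\sigma)\qquad\text{for all }\sigma,\tau\ge1.
\end{equation}
In graphs that follow this rule, most nodes have type $\infty$ and must stay unmatched, while their neighbors of type $k$ must be matched. The two types are hard to tell apart.

\subsection{Pointer Algorithms}
Suppose that there is an algorithm as in Theorem~\ref{thm:pointer}. Let $k$ be maximal with $\beta^{k+1}\le\Delta$. Then $\log\Delta=\Theta(k\log\beta)$ and $\log\log\Delta=\Theta(\log\beta)$. All $o(1)$ terms refer to $\Delta\to\infty$.

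\paragraph{From Pointers to Probes}
A \emph{probe} of an already discovered node returns its neighbors. To compute the state of $v$ after $i+1$ rounds, we compute its state after $i$ rounds, and then the states of its contacts after $i$ rounds in parallel. So the output of $v$ can be computed with $(S+1)^t$ probes in $2^t$ batches.

An MIS algorithm, applied to the line graph, decides whether $v$ is matched if we simulate it for all edges at $v$ in parallel. In that case we first replace $\Delta$ by $\Delta/2$, which affects only constants. In both cases, we obtain a procedure that starts at $v$, makes at most $Q=S^{4t}$ probes in $R=2^{t+1}$ batches, and reports whether $v$ is matched. Note that $\log Q=O(\log^2\Delta)$.

\paragraph{The Hard Graph}
Let $N$ be a multiple of $\beta^{2k}$ between $Q^2\Delta^5$ and $2Q^2\Delta^5$. Take a set $V_\sigma$ of $\mu(\sigma)N$ nodes for each type $\sigma$. Join nodes of $V_\sigma$ and $V_\tau$ independently with probability
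\[
p_{\sigma\tau}=\frac{\Delta P(\sigma,\tau)}{2|V_\tau|}\le\frac{\beta\Delta}{N},
\]
which is symmetric by \eqref{eq:rev}. For large $C$, we can pad this graph, or its line graph, with isolated vertices to size $n$. Identifiers are assigned at random.

Expected degrees are at most $\Delta/2$, so the maximum degree is at most $\Delta$ with probability $1-o(1)$. Half of $V_\infty$ and a tenth of $V_k$ span no edge with probability at most $e^{-\beta N/40}$, and there are at most $4^N$ such pairs of sets. Thus, with probability $1-o(1)$, every such pair spans an edge.

Since $V_\infty$ is independent, \eqref{eq:small} shows that any matching covers at most $2\%$ of it. A maximal matching therefore covers at least $90\%$ of $V_k$. So the procedure reports ``matched'' with probability at most $0.12+o(1)$ from a random node of $V_\infty$, and at least $0.81-o(1)$ from a random node of $V_k$.

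\paragraph{The Explored Tree}
We replace the graph by a random tree rooted at the start node. Each node has $\min\{\mathrm{Poisson}(\Delta/2),\Delta\}$ \emph{slots}. Each slot $x$ has an independent label $\ell(x)$, and an independent seed that decides its type if it is lifted. Its type follows the child rule. Slots of type $0$ are empty, and the others are the children.

This changes the distribution of the procedure's view by $o(1)$. Indeed, expose the edges at a node when it is probed. Only $O(\Delta Q)$ nodes have been seen, so a probe finds a new edge to one of them with probability $O(\beta\Delta^2Q/N)$. The number of new neighbors in $V_\tau$ is binomial, and is within total variation distance $O(\Delta Qp_{\sigma\tau}+|V_\tau|p_{\sigma\tau}^2)$ of $\mathrm{Poisson}(\Delta P(\sigma,\tau)/2)$. Over all types and probes, the error is $O(k\beta^2\Delta^2Q^2/N)=o(1)$. Truncating the numbers of slots adds $Qe^{-\Delta/6}=o(1)$.

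We fix the numbers of slots, the seeds, the identifiers, and the algorithm's random bits, so that only the labels are random. A probe now reveals which slots of a node are empty. Let $E_s$ consist of the root and all slots of the nodes probed in the first $s$ batches. For $x\in E_s$, define bottom-up a \emph{cutoff} and, unless $x$ is the root, a \emph{height}:
\[
b_s(x)=2+\max\{h_s(y):y\in E_s\text{ is a slot of }x\},\qquad h_s(x)=\min\{\ell(x),b_s(x)-1\}.
\]
Here $\max\emptyset=0$, and we put $b_s(x)=2$ for $x\notin E_s$. Both quantities are nondecreasing in $s$. The procedure learns nothing about a label beyond its cutoff, in the following sense.

\begin{lemma}\label{lem:cutoff}
Change the labels and the root type, while preserving $\min\{\ell(x),b_s(x)\}$ for every slot $x\in E_s$, and preserving the minimum of the root type and the root's cutoff. Then the answers in the first $s$ batches, the sets $E_1,\dots,E_{s+1}$, and the function $b_s$ do not change.
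\end{lemma}

\begin{proof}
Write $b=b_s$ and $h=h_s$ for the original values. We show top-down that the type of each $y\in E_s$, truncated at $b(y)$, is preserved. Let $y$ be a slot of $x$, so that $b(x)\ge h(y)+2$.

If $\ell(y)<b(y)$, the label is unchanged and $b(x)\ge\ell(y)+2$. Either the type of $x$ is unchanged, and so is that of $y$, or both versions of it are at least $\ell(y)+2$, and $y$ has type $\ell(y)$ in both.

Otherwise, both labels of $y$ are at least $b(y)$, and $b(x)\ge b(y)+1$. If both types of $x$ are at least $b(y)+1$, then both types of $y$ are at least $b(y)$, whether or not $y$ is lifted. If not, $x$ has the same type $\sigma\le b(y)$ in both versions, and $y$ is lifted with the same seed.

Cutoffs are positive, so the same slots of $E_s$ are empty. By induction on the batches, the probes and answers are the same. A bottom-up induction shows that heights and cutoffs are the same.
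\end{proof}

Let $d=\lceil\sqrt{\log_\beta S}\,\rceil$. Since $d^2\ge k$ and $t=O(c_0k/d)$, we have $R\le\beta^d$ for small $c_0$. For a slot $x\in E_s$, define its \emph{excess}
\[
X_s(x)=\sum_{y}\max\{0,\ \ell(y)-b_{s-1}(y)-d\},
\]
where $y$ ranges over the slots on the path from the root to $x$, including $x$. Let $X^*$ be the largest excess over all $s\le R$ and all slots $x\in E_s$.

\begin{lemma}\label{lem:excess}
With probability at least $0.99$, we have $X^*=O(td^2)$.
\end{lemma}

\begin{proof}
Fix $s$. By Lemma~\ref{lem:cutoff}, the labelings are partitioned into product sets, on each of which $E_s$ and $b_{s-1}$ are fixed. In such a set, each label is fixed, or unconstrained, or constrained only to be at least its cutoff. Conditioned on the set, the labels are thus independent, and $\Pr[\ell(y)\ge b_{s-1}(y)+j]\le\beta^{-j}$ for $j\ge1$.

Each summand $Y$ of $X_s(x)$ therefore satisfies $\E[\beta^{Y/2}]\le1+\sum_{j\ge1}\beta^{j/2-d-j}\le1+\beta^{-d}$. There are at most $R\le\beta^d$ summands, so $\E[\beta^{X_s(x)/2}]\le e$. Summing over at most $\Delta Q$ slots and $R$ batches gives $\E[\beta^{X^*/2}]\le eR\Delta Q=S^{O(t)}$. Markov's inequality finishes the proof.
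\end{proof}

The next lemma is deterministic. It says that, without excess, gaining a large multiple of $d$ in height requires doubling the number of batches.

\begin{lemma}\label{lem:height}
Every slot $x\in E_R$ has $h_R(x)\le14d\log R+5d+38X^*/d$.
\end{lemma}

\begin{proof}
Let $H_s(x)$ be the maximum of $h_s$ over $x$ and its descendants in $E_s$, and let $H_s(x)=-\infty$ if $x\notin E_s$. Put $\Gamma=14d$. For a slot $x\in E_s$, define
\[
M_s(x)=\max_{s'\le s}\big(H_{s'}(x)+\Gamma\log(s-s'+1)\big),\qquad
\Phi(x,s)=2H_s(x)-M_s(x)+38X_s(x)/d.
\]
Since $H_s\le M_s\le H_s+\Gamma\log R$, we have $H_s(x)-\Gamma\log R\le\Phi(x,s)\le H_s(x)+38X^*/d$. So it suffices to find a maximizer $(x,r)$ of $\Phi$ with $H_r(x)<5d$.

Take a maximizer with $x$ as deep as possible, and write $g=H_r(x)$ and $M=M_r(x)$. Passing to a descendant or to an earlier time never increases $M_s$ and never decreases $X_s$. Hence $h_r(x)=g$, since otherwise a deeper slot would also be a maximizer.

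Suppose that $g\ge5d$. By the definition of heights, there is a downward path $x=x_0,\dots,x_d=y$ in $E_r$ with $h_r(x_i)\ge g-i$, and hence $\ell(x_i)\ge g-d$. Below, $s$ and $s'$ range over the times up to $r$ at which $y$ has been explored. As $y$ is deeper than $x$, we have $\Phi(y,s)<\Phi(x,r)$, and thus
\begin{equation}\label{eq:deeper}
M_s(y)>M-2\big(g-H_s(y)\big).
\end{equation}
Define
\[
f(s)=M-H_s(y)-\Gamma\log(r-s+1)\ge0,\qquad z(s)=g-M+\Gamma\log(r-s+2).
\]
These definitions and that of $M$ give
\begin{equation}\label{eq:fz}
H_{s-1}(x)\le g-z(s),\qquad H_s(y)\ge g-z(s)-f(s).
\end{equation}

We claim that $f(s)\le14d$ implies $z(s)<5d$. Otherwise, let $z=\min\{z(s),g\}\ge5d$. By \eqref{eq:fz}, each of $x_1,\dots,x_d$ has $b_{s-1}(x_i)\le2+g-z$, and so contributes at least $z-2d-2\ge z/5$ to $X_s(y)$. Also, $H_s(y)\ge g-z-14d$, by \eqref{eq:fz} and $H_s(y)\ge0$. Therefore
\[
\Phi(y,s)-\Phi(x,r)\ge-2z-28d+38z/5\ge0,
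\]
a contradiction. This proves the claim.

Since $H_r(y)\ge g-d$, inequality \eqref{eq:deeper} gives $M_r(y)>M-2d$. That is, some $s$ has $f(s)<2d$. By the claim and \eqref{eq:fz}, we get $H_s(y)>g-7d$, and \eqref{eq:deeper} now gives $M_s(y)>M-14d$. That is, some $s'\le s$ satisfies
\[
f(s')+\Gamma\log\frac{r-s'+1}{s-s'+1}<14d=\Gamma.
\]
Both terms are nonnegative. So $f(s')<14d$ and $r-s\le s-s'$. The latter means that $r-s'+2\ge2(r-s+1)$, whence
\[
z(s')\ge g-M+\Gamma\log(r-s+1)+\Gamma=g-H_s(y)-f(s)+\Gamma>12d.
\]
This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointer}]
Run the procedure from a root of type $\infty$. By Lemmas~\ref{lem:excess} and~\ref{lem:height}, with probability at least $0.99$ all heights are $O(td)=O(c_0k)$. For small $c_0$, the root then has cutoff at most $k$. By Lemma~\ref{lem:cutoff}, changing its type to $k$ does not change the output. The probabilities of reporting ``matched'' from $V_\infty$ and from $V_k$ thus differ by at most $0.01+o(1)$. But we showed that they differ by at least $0.69-o(1)$.
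\end{proof}

\subsection{Arbitrary \mpc Algorithms}
We now prove Theorem~\ref{thm:cond}. We may assume that $\eps\le1$. Given a large $N$, let $k=\lfloor\log^{\eps/4}N\rfloor$. Choose $\Delta=\beta^{O(k^2)}$ such that all numbers $\Delta P(\sigma,\tau)$ are integers; the product of $\beta^k$ and the $k$ integers $\beta^{2k}\sum_{\tau\ge\sigma+2}\mu(\tau)$ will do.

Let $T_\sigma$ be the tree of depth $k+2$ with a root of type $\sigma$ in which every non-leaf of type $\tau$ has exactly $\Delta P(\tau,\tau')$ neighbors of each type $\tau'\ge1$, counting its parent. Here ``leaf'' means a node of depth $k+2$. Let $F$ be the disjoint union of these trees. It has $2^{O(k^3\log k)}=N^{o(1)}$ nodes.

Suppose that an algorithm finds a maximal matching in $N$ disjoint copies of $F$ in $o(\log\log N)$ rounds. This also covers the MIS case, since the line graph can be built in $O(1)$ rounds and has degree less than $2\Delta\le2^{\log^\eps N}$. We make the output always a matching by discarding it when it is not. We always relabel the nodes uniformly at random and sort the edges, which takes $O(1)$ rounds by sorting random keys.

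A \emph{site} is a node or an edge of $F$. Let $\varphi(w)$ be the probability that a given copy of the site $w$ is matched. Because of the relabeling, this does not depend on the copy, or on how the forest was presented. Two nodes, or two edges, are \emph{alike} if an isomorphism of their $(k-1)$-hop neighborhoods maps one to the other. Put $\eta=1/(10\Delta)$.

\begin{lemma}\label{lem:alike}
There are alike sites $w_0,w_1$ with $|\varphi(w_0)-\varphi(w_1)|>\eta$.
\end{lemma}

\begin{proof}
Call two types \emph{$j$-equal} if they are equal or both exceed $j$. For $j\ge1$, non-leaves of $j$-equal types have equally many neighbors in each class of $(j-1)$-equality, because $P(\sigma,\tau)=q_\tau$ whenever $0\le\tau<j<\sigma$. Pairing up children, we get the following by induction on $j$: nodes of $j$-equal types have isomorphic subtrees of depth $j$, provided that their parents are $(j-1)$-equal or both absent, and no leaf is reached earlier. In particular, the root of $T_\infty$ and its children of type $k$ are alike.

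Suppose that the lemma fails. Write $\varphi(\sigma)$ for the value at the root of $T_\sigma$, and $\varphi(\sigma,\tau)$ for the value at an edge from that root to a child of type $\tau$. Then $\varphi(\sigma)=\sum_{\tau\ge1}\Delta P(\sigma,\tau)\varphi(\sigma,\tau)$. The edges that define $\varphi(\infty,\tau)$ and $\varphi(\tau,\infty)$ are alike. So \eqref{eq:rev} and \eqref{eq:small} give
\[
\varphi(\infty)\le\Delta\eta+\sum_{\tau=1}^k\mu(\tau)\Delta P(\tau,\infty)\varphi(\tau,\infty)\le0.1+\sum_{\tau=1}^k\mu(\tau)\varphi(\tau)\le0.12.
\]
A child of type $k$ of the root of $T_\infty$ is then matched with probability at most $0.12+\eta$. With probability more than $1/2$, the root and this child are both unmatched, which contradicts maximality.
\end{proof}

\begin{lemma}\label{lem:compose}
Any $k-1$ permutations of $\{1,\dots,N\}$ can be composed w.h.p.\ in $o(\log\log N)$ rounds, with local memory $N^{\delta+o(1)}$ and polynomial total memory.
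\end{lemma}

\begin{proof}
With $N^{o(1)}$ parallel runs, we estimate all values $\varphi(w)$ to within $\eta/100$. By Lemma~\ref{lem:alike}, we can then select alike sites $w_0,w_1$ whose values differ by at least $\eta/2$. Identify their $(k-1)$-hop neighborhoods with one tree $Y$, and let $Y_i$ be its nodes at distance $i$ from the site.

Let $\pi=\pi_{k-1}\circ\dots\circ\pi_1$ be the desired composition, and let $f\colon\{1,\dots,N\}\to\{0,1\}$ be any given function. Create a node $(x,y)$ for each $1\le x\le N$ and $y\in Y$. For each edge $yy'$ with $y\in Y_{i-1}$ and $y'\in Y_i$, join $(x,y)$ to $(\pi_i(x),y')$. If the sites are edges, also join the two nodes of each $\{x\}\times Y_0$. Finally, attach to each $\{x\}\times Y_{k-1}$ a copy of everything in $F$ outside the neighborhood of $w_{f(x)}$. All this takes $O(1)$ rounds.

Whatever the permutations are, the result is isomorphic to $N$ copies of $F$. In it, $\{x\}\times Y_0$ is a copy of the site $w_{f(\pi(x))}$, and so is matched with probability $\varphi(w_{f(\pi(x))})$. Hence $O(\eta^{-2}\log N)$ parallel runs determine $f(\pi(x))$ for all $x$ w.h.p. Doing this in parallel with $f$ equal to each binary digit yields $\pi$.
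\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Consider a 1-vs-2-cycles instance, and let $N$ be its number of directed edges, that is, twice its number of nodes. Let $\pi$ map each directed edge to the next one along its cycle. There are two cycles exactly when $\pi^{N/4}$ is the identity.

Writing $N/4$ in base $k-1$, we can compute this power with $O(\log N/\log k)$ applications of Lemma~\ref{lem:compose}. As $\log k=\Theta(\log\log N)$, this takes $o(\log N)$ rounds, contradicting the conjecture.
\end{proof}

\end{document}
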